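\documentclass{amsart}
\usepackage{amssymb}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\G{{\mathbb G}}
\def\MM{{\mathbb M}}
\def\AA{{\mathcal A}}
\def\BB{{\mathcal B}}
\def\RR{{\mathcal R}}
\def\WW{{\mathsf W}}
\def\Bir{\mathrm{Bir}}
\def\Aut{\mathrm{Aut}}
\def\Pic{\mathrm{Pic}}
\def\Br{\mathrm{Br}}
\def\Gal{\mathrm{Gal}}
\def\ev{\mathrm{ev}}
\def\vol{\mathrm{vol}}
\def\qD{\tfrac14\Delta}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Theta groups and fourfolds]{Theta groups and birational automorphisms of fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all complex fourfolds whose groups of birational automorphisms are not Jordan. This solves a classification problem of V. L. Popov in dimension four. The main new tool is a birational obstruction to good reduction, which is read off from the quantum cohomology of the total space of a family of threefolds.
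\end{abstract}

\maketitle

\section{Introduction}

Varieties are irreducible, and they are defined over $\C$ unless another field is named. We write $\Bir(X)$ for the group of birational automorphisms of $X$ over its ground field. We call $X$ {\sl ruled} if it is birational over that field to a product $Y\times\P^1$.

\begin{defn}[\cite{Po11}]
A group is {\sl Jordan} if its finite subgroups have commutative subgroups of uniformly bounded index.
\end{defn}

Popov \cite{Po11,Po14} asked for a description of the varieties $X$ with Jordan $\Bir(X)$. Zarhin \cite{Za} embedded Mumford's theta groups in $\Bir(B\times\P^1)$, where $B$ is a nonzero abelian variety, and deduced that this group is not Jordan. Together with \cite{Po11}, this settled the case of surfaces. Prokhorov and Shramov \cite{PS18} settled the case of threefolds.

In higher dimension, $\Bir(X)$ is known to be Jordan if $X$ is not uniruled or has irregularity zero \cite{PS14,PS16,Bi}, and for certain fibrations into conics and surfaces without sections \cite{BZ,SV}. Its finite subgroups always have nilpotent subgroups of class at most two and bounded index \cite{Gu}. We give the complete answer in dimension four. Dimension five and higher remains open.

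\begin{thm}
\label{main}
For a smooth projective fourfold $X$ the following are equivalent.
\begin{enumerate}
\item $\Bir(X)$ is not Jordan.
\item $X$ is ruled, and $\Bir(X)$ induces uncountably many automorphisms of the Albanese variety of $X$.
\item $X$ is birational to $Y\times\P^1$, where $Y$ is a threefold of one of two types:
\begin{enumerate}
\item a nonzero abelian variety $B$ acts faithfully on $Y$;
\item $Y$ is a conic bundle over a smooth projective surface $T$, and a nonzero abelian variety $B$ acts faithfully on $T$, preserving the ramification divisor of the class in $\Br(\C(T))$ of the generic fibre.
\end{enumerate}
\end{enumerate}
\end{thm}

Up to \'etale covers, this is a converse to Zarhin's theorem.

\begin{cor}
\label{etale}
If $X$ is a smooth projective fourfold and $\Bir(X)$ is not Jordan, then a finite \'etale cover of $X$ is birational to $B\times\P^1\times Y_0$ for some nonzero abelian variety $B$ and some variety $Y_0$.
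\end{cor}

\begin{proof}[Proof of Corollary \ref{etale} (modulo Theorem \ref{main})]
If $B$ acts faithfully on a smooth projective variety $Y$, then the Nishi--Matsumura theorem gives an integer $m>0$ and a morphism
\begin{equation}
\label{NM}
\psi:Y\to B,\qquad \psi(b\cdot y)=\psi(y)+mb .
\end{equation}
The pullback of $Y$ under multiplication by $m$ is $B\times\psi^{-1}(0)$. This settles type (a). In type (b) we may likewise assume that $T=B\times T_0$. The Brauer class then comes from $H^2(B\times T_0^\circ,\mu_2)$, where $T_0^\circ$ is an affine curve or a point. By the K\"unneth formula, multiplication by $2$ on $B$ kills this group.
\end{proof}

The hard case of Theorem \ref{main} is that of a fibration into rationally connected threefolds over an elliptic curve. We show that its generic fibre is birational to $S\times\P^1$ for a surface $S$, and that infinitely many translations of the base preserve the birational type of $S\times\P^1$. They need not preserve the ruling. So we have to recover enough of $S$ from $S\times\P^1$.

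Let $S$ be a minimal geometrically rational surface with $K_S^2\le4$ over a field of characteristic zero, and let $\bar S$ be its extension to the algebraic closure. Then $S$ is either a del Pezzo surface of Picard rank one or a conic bundle. A {\sl cross-ratio of $S$} is the cross-ratio of four degenerate fibres of a conic bundle on $\bar S$. In the first case we allow all conic bundles on $\bar S$, and in the second only the given one. We call $S$ {\sl good} at a discrete valuation if the Galois action on $\Pic(\bar S)$ is unramified there, and no cross-ratio of $S$ reduces to $0$, $1$ or $\infty$ at a place above it.

\begin{thm}
\label{good}
Let $x$ be a prime divisor on a smooth variety $\BB$, and let $S$ be a minimal geometrically rational surface over $\C(\BB)$ with $K_S^2\le4$. Suppose that $S\times\P^1$ is birational to the generic fibre of a smooth projective scheme over the local ring of $x$. Then $S$ is good at $x$.
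\end{thm}

The proof uses Iritani's blowup formula \cite{I1,I2} and the idea of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} of splitting quantum cohomology at a generic invariant parameter; see also \cite{CKK}. Local factors of even quantum cohomology are applied to the rationality of conic bundles in \cite{CKPZ}, and a criterion that avoids quantum computations appears in \cite{BFGMP}. Here we work on the total space of a family and keep track of the classes supported on a single fibre. These detect a collision of two degenerate conics even when the local monodromy is trivial. The computation is related to Seidel's detection of squared Dehn twists \cite{Se}.

Section \ref{theta} constructs the finite groups and reduces the converse to a statement about rationally connected varieties. Sections \ref{quantum} and \ref{surfaces} prove Theorem \ref{good}. Sections \ref{pencils} and \ref{cyclic} produce the ruling, and Section \ref{end} finishes the proof of Theorem \ref{main}.

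\section{Theta groups and rationally connected fibrations}
\label{theta}

\begin{proof}[Proof that {\rm (3)} implies {\rm (1)} and {\rm (2)} in Theorem \ref{main}]
Consider type (b), with Brauer class $\beta$ and ramification divisor $\Delta$. The class $\beta$ comes from $H^2(T\setminus\Delta,\mu_2)$, on which the connected group $B$ acts trivially. A conic is determined by its Brauer class, so every $b\in B$ lifts to $\Bir(Y)$. In view of \eqref{NM}, this proves (2) for both types.

Let $p$ be an odd prime. In type (b), the corestriction of $\beta$ to $\C(T)^{B[p]}$ restricts to $\beta$. It has the same index as $\beta$, because the extension has odd degree. Thus the conic descends to $\C(T)^{B[p]}$. So for both types $B[p]$ acts birationally on $Y$, and there is a map $\psi:Y\to B$ satisfying \eqref{NM} for $b\in B[p]$.

Now we follow \cite{Za}. Let $L$ be an ample line bundle on $B$ and let $p$ be large. The theta group of $L^p$ contains a central extension of $B[p]$ by $\mu_p$ with nondegenerate commutator pairing \cite[Sect.~1]{Mu}. Its commutative subgroups have index at least $p$. It acts faithfully on the total space of $\psi^*L^p$, which is birational to $Y\times\P^1$.
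\end{proof}

We will use two boundedness theorems, both over an algebraically closed field of characteristic zero.
\begin{itemize}
\item[(B1)] Fix a dimension and $\epsilon>0$. The projective varieties $W$ of this dimension that have a big boundary $\Theta$, with $K_W+\Theta\sim_\Q0$ and $(W,\Theta)$ $\epsilon$-lc, form a bounded family \cite[Cor.~1.2]{Bi}.
\item[(B2)] A finite group acting faithfully on a smooth projective rationally connected $n$-fold has a subgroup, of index bounded in terms of $n$, that fixes a point and hence embeds in $\mathrm{GL}_n$ \cite{PS16,Bi}.
\end{itemize}

Let $X\dashrightarrow Z$ be the maximal rationally connected fibration of a fourfold. Put $K=\C(Z)$, and let $V$ be a smooth projective model over $K$ of the generic fibre. There is an exact sequence
$$1\to\Bir(V)\to\Bir(X)\to\Bir(Z),$$
and $Z$ is not uniruled \cite{GHS}. Either of (1), (2) in Theorem \ref{main} forces $1\le\dim Z\le3$, by the results quoted in the Introduction. We assume this from now on.

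Take for $Z$ a minimal model. Then $A=\Aut^0(Z)$ is an abelian variety. Birational automorphisms of $Z$ are isomorphisms in codimension one, so they act on the N\'eron--Severi lattice. The kernel of this action fixes an ample class. It therefore consists of automorphisms and contains $A$ with finite index. Hence $A$ has countable index in $\Bir(Z)$, and by Minkowski's theorem it meets every finite subgroup in a subgroup of bounded index (cf.\ \cite{PS14}). We now replace $Z$ by an $A$-equivariant resolution. Let $\Gamma\subset A$ be the subgroup of elements that lift to $\Bir(X)$.

\begin{thm}
\label{ruled}
If $V$ is not ruled over $K$, then the finite subgroups of $\Bir(V)$ have bounded order.
\end{thm}

The proof is in Section \ref{cyclic}.

\begin{cor}
\label{star}
If {\rm (1)} or {\rm (2)} of Theorem \ref{main} holds, then $V$ is ruled over $K$ and $\Gamma$ is infinite.
\end{cor}

\begin{proof}[Proof (modulo Theorem \ref{ruled})]
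Assume (2). Any ruling of $X$ is vertical over $Z$, so $V$ is ruled. The group $\Bir(X)$ acts on the Albanese variety through $\Bir(Z)$, so $\Gamma$ is uncountable.

Assume (1). If $\Gamma$ were finite, finite subgroups of $\Bir(X)$ would have bounded image in $\Bir(Z)$, and $\Bir(X)$ would be Jordan by (B2). If $V$ were not ruled, each finite subgroup would be, up to bounded index, a central extension of a commutative group of rank at most $6$ by a group of bounded order. The centre of such an extension has bounded index.
\end{proof}

\section{Quantum cohomology}
\label{quantum}

Let $C$ be a smooth projective curve of positive genus. Let $M$ be smooth and projective, possibly disconnected, with a morphism to $C$. We write $H(M)$ for its {\sl even} cohomology with complex coefficients. For $v\in C$ let $I_v=I_v(M)\subset H(M)$ be the kernel of restriction to the complement of the fibre over $v$. For all but finitely many $v$ this is one and the same subspace $I=I(M)$, and $I\subset I_v$ for every $v$.

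Consider the genus zero Gromov--Witten operations
\begin{equation}
\label{op}
(\alpha_1,\dots,\alpha_n)\mapsto \ev_{0*}\Bigl(\psi_0^{k_0}\prod_{i=1}^n\psi_i^{k_i}\ev_i^*\alpha_i\cap[\overline{\mathcal M}_{0,n+1}(M,d)]^{\rm vir}\Bigr).
\end{equation}
Every connected curve of genus zero in $M$ lies in a fibre. Therefore {\sl if one input belongs to $I_v$, so does the output}.

Let $U\subset H(M)$ be a graded unital subalgebra containing $c_1(M)$ and an ample class. Let $N_U$ be the image of the monoid of effective curve classes in the dual of $U\cap H^2(M)$. We call $U$ a {\sl marking} if, for each $\delta\in N_U$, it is closed under the sum of the operations \eqref{op} over all $d$ with image $\delta$. For example, the invariants of a finite group of automorphisms of $M$ form a marking.

Let $\RR_U$ be the graded completion of $\C[N_U][t]$, where $t$ denotes linear coordinates on $U$. It is a domain. The big quantum product $\star$ at the generic point $\tau$ of $U$ is defined over $\RR_U$. Extending scalars to an algebraically closed field containing $\RR_U$, we get a commutative algebra $\AA=\AA(M,U)$ with underlying space $H(M)$. The subspaces $I_v$ are ideals. The algebra is a product of local algebras, which are mutually orthogonal for the Poincar\'e pairing.

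\begin{defn}
A local factor $R$ of $\AA$ is {\sl essential} if $\dim(R\cap I)\ge3$. Let $e\in\AA$ be the sum of the idempotents of the essential factors. A point $v\in C$ is {\sl bad} for $(M,U)$ if $e\star I_v\ne e\star I$.
\end{defn}

\begin{rem}
\label{fibre}
Suppose that $M\to C$ is surjective with connected fibres. A point with smooth fibre is never bad, since $I_v=I$ there. Let $\Phi$ be a smooth fibre and $\rho:H(M)\to H(\Phi)$ the restriction. Virtual classes commute with base change, so $\rho$ commutes with the operations \eqref{op}. Hence $\rho$ maps $\AA$ onto a subalgebra of the quantum cohomology of $\Phi$ at $\rho(\tau)$, with the induced Novikov variables. We have $\rho(I)=0$ and $I=(\ker\rho)^\perp$. Consequently $\dim(R\cap I)=\dim\rho(R)$ for every local factor $R$.
\end{rem}

\begin{lem}
\label{mono}
If $U\subset U'$ are markings and $v$ is bad for $(M,U')$, then $v$ is bad for $(M,U)$.
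\end{lem}

\begin{proof}
The algebra for $U$ is the specialization of the algebra for $U'$ along $\RR_{U'}\to\RR_U$. Extend this specialization to a valuation ring with algebraically closed fraction field. This ring is henselian, so over it the algebra is a product of local algebras lifting the local factors of $\AA(M,U)$. The free modules $I$ and $I_v/I$ split accordingly. Each local factor of $\AA(M,U')$ lies in one of these lifts. If it contributes at least $3$ to the rank of $I$ and at least $1$ to the rank of $I_v/I$, then so does that lift.
\end{proof}

Let $\tilde M\to M$ be the blowup of a smooth centre $\imath:\Sigma\hookrightarrow M$ of pure codimension $r\ge2$, with exceptional divisor $D$. As in the equivariant setting of \cite{KKPY,CKK}, the centre may have several components. We use the standard identification
\begin{equation}
\label{dec}
H(\tilde M)=H(M)\oplus H(\Sigma)^{r-1}.
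\end{equation}
It holds over every open subset of $C$, so $I_v(\tilde M)=I_v(M)\oplus I_v(\Sigma)^{r-1}$.

We recall Iritani's theorem \cite[Th.~1.1, Cor.~1.2, Sect.~5.8]{I1}; the formulas are collected in \cite[Sect.~3]{I2}. Let $Q$ be the Novikov variable of $M$. Embed the Novikov ring of $\tilde M$ in the graded completion of $\C[q^{\pm1/2(r-1)}][Q]$ by sending a curve class $d$ to its image in $M$ times $q^{-D\cdot d}$. Over this ring there are an invertible formal change of variables $\tilde\tau\leftrightarrow(t,s_0,\dots,s_{r-2})$ and an isomorphism $\Psi$ of quantum $D$-modules. The source of $\Psi$ is the module of $\tilde M$ at $\tilde\tau$. Its target is the sum of the modules of $M$ at $\tau^\circ+t$ and of $\Sigma$ at $\varsigma_j^\circ+s_j$. At $z=0$, the map $\Psi$ is an isomorphism of modules over an isomorphism of quantum cohomology rings. These data preserve parity and have the following two properties.

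\begin{itemize}
\item[(I1)] The classes $\tau^\circ$, $\varsigma_j^\circ$ and the value $\Psi^\circ$ of $\Psi$ at $Q=t=s=0$ are given, in terms of \eqref{dec}, by universal expressions in $\imath^*$, $\imath_*$, cup products and Chern classes of the normal bundle. Moreover $\tau^\circ=O(q^{-1})$.
\item[(I2)] Let $\MM$ be the direct sum of the fundamental solutions for $M$ and $\Sigma$, normalized to be the identity at $Q=t=s=0$. It is built from cup products and the operations \eqref{op}. Then $\Psi$ and $\tilde\tau$ are determined by the Birkhoff factorization
$$(\Psi^\circ)^{-1}\MM=\MM'\Psi^{-1},\qquad \MM'=\mathrm{id}+O(z^{-1}),\qquad \MM'1=1+\tilde\tau z^{-1}+O(z^{-2}),$$
in which $\Psi$ involves no negative powers of $z$.
\end{itemize}

\begin{prop}
\label{blowup}
Suppose that $\dim\Sigma\le2$. Let $U$, $U_\Sigma$ and $\tilde U=U\oplus U_\Sigma^{r-1}$ be markings of $M$, $\Sigma$ and $\tilde M$. Assume that $\imath^*U\subset U_\Sigma$, $\imath_*U_\Sigma\subset U$, $U_\Sigma\cap H^0(\Sigma)=\C$, and that $U_\Sigma$ contains the Chern classes of the normal bundle. Then $(M,U)$ and $(\tilde M,\tilde U)$ have the same bad points.

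If a finite group acts compatibly on $C$, $M$, $\Sigma$, and the markings are its invariants, then its representations on $e\star I$ for $M$ and for $\tilde M$ are isomorphic.
\end{prop}

\begin{proof}
Specialize $Q$ to $N_U$, and take $t\in U$ and $s_j\in U_\Sigma$. By (I1) we have $\tau^\circ\in U$ and $\varsigma_j^\circ\in U_\Sigma$. Hence $\Psi^\circ$ and $\MM$ preserve the subspaces $\tilde U$ and $I_v(\tilde M)$ of \eqref{dec}, and they commute with the group if there is one. The operator $(\Psi^\circ)^{-1}\MM\Psi^\circ$ equals the identity at $Q=t=s=0$. Its Birkhoff factors are computed order by order in $(Q,t,s)$, by multiplying terms already found and separating negative from nonnegative powers of $z$. So $\MM'$ and $\Psi$ have the same properties. In particular $\tilde\tau\in\tilde U$.

By dimension, the change of variables restricts to a formal isomorphism between $U\oplus U_\Sigma^{r-1}$ and $\tilde U$. Since $\tilde U\cap H^2=(U\cap H^2)\oplus\C[D]$, the ring $\RR_{\tilde U}$ embeds in the resulting common coefficient ring. So does $\RR_U$, as one sees by setting $q^{-1}=0$ in $\tau^\circ+t$.

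Thus, over a common field, $\Psi|_{z=0}$ takes the local factors of $\AA(\tilde M,\tilde U)$ to those of $\AA(M,U)$ and of $r-1$ quantum cohomology algebras of $\Sigma$. It respects all $I_v$. A local factor for $\Sigma$ lies in the cohomology of a single component $\Sigma_0$. The space $I(\Sigma_0)$ is spanned by at most two classes: a point, and a component of a general fibre. So these factors are not essential, and both assertions follow.
\end{proof}

\section{Good reduction of rational surfaces}
\label{surfaces}

Let $Y\to C$ be a smooth projective threefold. Suppose that its generic fibre has a birational morphism to a conic bundle over $\P^1$ with four chosen degenerate fibres, whose components are defined over $\C(C)$. Let $a_1,\dots,a_4$ be the pullbacks, to a general fibre $Y_c$, of the differences of the two components. They are orthogonal and $a_i^2=-4$. Let $\Lambda$ be their span. The reflections in $(a_i\pm a_j)/2$ generate the Weyl group $\WW$ of type $D_4$. It contains the element $-1$, and it acts irreducibly on $\Lambda$ and trivially on $\Lambda^\perp$.

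The surface $Y_c$ deforms to a blowup of $\P^2$ at general points. There these reflections become transpositions of the points and quadratic Cremona transformations. By deformation invariance, $\WW$ preserves the Gromov--Witten invariants of $\Phi=Y_c\times\P^1$. Put
$$M=Y\times\P^1,\qquad U'=\rho^{-1}\bigl(H(\Phi)^{\WW}\bigr).$$
By Remark \ref{fibre}, $U'$ is a marking as soon as it contains an ample class.

\begin{lem}
\label{D4}
For every marking $U\subset U'$, we have $\Lambda\otimes H(\P^1)\subset\rho(e\star\AA(M,U))$.
\end{lem}

\begin{proof}
The algebra $\rho(\AA)$ contains $\Lambda\otimes H(\P^1)$. So it is $\WW$-stable, and $\WW$ acts on it by algebra automorphisms. Its irreducible constituents are trivial or isomorphic to $\Lambda$. The permutation representation on an orbit of local factors is a quotient of $\rho(\AA)$, so it has the form $1+k\Lambda$. The trace of $-1$ on it is $1-4k\ge0$, whence $k=0$. Thus every local factor of $\rho(\AA)$ is $\WW$-stable. Those that contain a copy of $\Lambda$ have dimension at least $4$. Now apply Remark \ref{fibre}.
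\end{proof}

Next we compute one example. Let $\lambda:C\to\P^1=\overline M_{0,4}$ be a nonconstant map of even degree. Let $P\to C$ be the minimal resolution of the pullback of the universal curve $\overline M_{0,5}$. It has four disjoint sections $\Delta_1,\dots,\Delta_4$. On $\overline M_{0,5}$, which is the plane blown up at four points, the sum of the four sections and a fibre is twice the class of a line. Therefore $\sum\Delta_i$ is the divisor of a section $s$ of some line bundle $L^2$. Let
$$Y^\flat=\{u^2-w^2=sy^2\}$$
be the smooth conic bundle over $P$ in the bundle of lines of $L\oplus L\oplus\mathcal O$, and put $M^\flat=Y^\flat\times\P^1$.

The preimage of $\Delta_i$ has two components. Their difference extends $a_i$, and we denote it by the same letter. The involution $\sigma:w\mapsto-w$ changes the sign of each $a_i$ and acts on $H(\Phi)$ as $-1\in\WW$. A $\sigma$-invariant ample class lies in $U'$, so $U'$ is a marking.

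\begin{lem}
\label{bad}
If $\lambda(v)\in\{0,1,\infty\}$, then $v$ is bad for $(M^\flat,U')$.
\end{lem}

\begin{proof}
The threefold $Y^\flat$ is a $\P^1$-bundle over $P$ blown up along four copies of $C$. So the anti-invariant part of its cohomology is $\bigoplus a_iH^*(C)$. It follows that an anti-invariant class in $H(M^\flat)$ that is killed by $\rho$ lies in $I$, and is zero if it has degree two. In particular $\sigma$ fixes $N_{U'}$, and it fixes $U'$ modulo $I$. The product on $\AA/I$ depends only on $\tau$ modulo $I$. Hence $\sigma$ is an automorphism of $\AA/I$.

By Remark \ref{fibre}, $\sigma$ fixes the image of $e$ in $\AA/I$. So $(1-e)\star a_i$ is anti-invariant modulo $I$. It is killed by $\rho$, by Lemma \ref{D4}. Therefore
$$a_i\equiv e\star a_i \pmod I.$$

Number the sections so that a component $E$ of the fibre of $P$ over $v$ meets $\Delta_1$ but not $\Delta_3$. Put
$$\omega=a_1\star a_1-a_3\star a_3 .$$
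Then $\omega\equiv e\star\omega \pmod I$. The class $\rho(a_1\star a_1)$ is fixed by $-1\in\WW$, hence by all of $\WW$. Since $\WW$ permutes the $a_i$ transitively, we get $\rho(\omega)=0$. This says that $\omega$ is orthogonal to $I$.

Let $\gamma\in I_v$ be the class of the surface $Y^\flat|_E\times\{\mathrm{pt}\}$. It is orthogonal to $I$ as well. The constant term of the pairing $(\omega,\gamma)$ is the intersection number
$$(a_1^2-a_3^2)\cdot\gamma=-4 .$$
Consequently
$$0\ne(\omega,\gamma)=(e\star\omega,\gamma)=(\omega,e\star\gamma),$$
and so $e\star\gamma\notin I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{good}]
Restrict everything to a general complete intersection curve in a compactification of $\BB$. It meets $x$ transversally at general points. By Bertini's theorem the Galois group acting on $\Pic(\bar S)$ does not change. So we may assume that $\BB$ is a projective curve.

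Fix a conic bundle on $\bar S$ and four of its degenerate fibres, as in the definition of a cross-ratio. Let $\lambda$ be their cross-ratio. Choose a Galois cover $C\to\BB$ of positive genus, with group $G$, over which $\Pic(\bar S)$ is split and the conic bundle has a section. If $\lambda$ is nonconstant, we also require that it have even degree on $C$. Let $v\in C$ lie over $x$.

By hypothesis, the base change of $S\times\P^1$ has a smooth projective $G$-equivariant birational model $M_0\to C$ whose fibre over $v$ is smooth and is fixed pointwise by the inertia group $G_v$. Let $Y\to C$ be any smooth projective $G$-equivariant threefold whose generic fibre has an equivariant birational morphism to $S_{\C(C)}$. Put $M=Y\times\P^1$ and $U=H(M)^G$.

Equivariant weak factorization \cite{AKMW} connects $M_0$ and $M$ by blowups and blowdowns of smooth projective $G$-varieties. We may take each centre to be a single $G$-orbit of components. All these varieties map to $C$, since $C$ has positive genus. Mark each variety and each centre by its $G$-invariants. Proposition \ref{blowup} gives:
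\begin{equation}
\label{concl}
\text{$v$ is not bad for $(M,U)$, and $G_v$ acts trivially on $e\star I(M)$.}
\end{equation}

Since $S$ is minimal, the Galois invariants in $\Pic(\bar S)_\Q$ are spanned by $K_S$ and, for a conic bundle, the fibre. The classes $a_i$ are orthogonal to them. Hence $U\subset U'$. The representation $e\star I$ is dual to $\rho(e\star\AA)$, which contains the $a_i$ by Lemma \ref{D4}. So $G_v$ fixes the $a_i$. As the conic bundle and the four fibres vary, the $a_i$ span the orthogonal complement of the invariants. Thus $\Pic(\bar S)$ is unramified at $x$.

Suppose that $\lambda(v)\in\{0,1,\infty\}$. Then $\lambda$ is nonconstant, and we may form $Y^\flat$. Its generic fibre and $S_{\C(C)}$ are two models of the projective line over $\C(C)(\P^1)$. Both have split nodal fibres at the four chosen points. Such a local model corresponds to an edge of the Bruhat--Tits tree, and $\mathrm{PGL}_2$ is transitive on edges. By weak approximation, there is a birational map between the two surfaces that is an isomorphism near these four fibres. Choose $Y$ so that this map induces a morphism $Y\to Y^\flat$. The two definitions of the $a_i$ then agree on $Y$ up to sign.

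By \cite{AKMW}, the morphism $Y\to Y^\flat$ has a weak factorization with connected centres, in which all the threefolds are projective over $Y^\flat$. Multiply it by $\P^1$. On each of the resulting fourfolds $U'$ contains an ample class: take the pullback of one from $M^\flat$ and subtract a small exceptional divisor. Mark the fourfolds by $U'$ and the centres by their whole even cohomology. The hypotheses of Proposition \ref{blowup} hold, because point classes and exceptional classes on the fibres are $\WW$-invariant. By Lemma \ref{bad}, the point $v$ is bad for $(M,U')$. By Lemma \ref{mono} it is bad for $(M,U)$. This contradicts \eqref{concl}.
\end{proof}

Over an algebraic group, goodness at every point implies homogeneity.

\begin{lem}
\label{homog}
Let $\G$ be an elliptic curve over $k=\C$, or the group $\G_m$ over a field $k\supset\C$. Let $S$ be one of the following objects over $k(\G)$:
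\begin{itemize}
\item a del Pezzo surface of Picard rank one and degree at most $4$ that is good at all closed points of $\G$;
\item a conic with a reduced divisor of degree at least $4$, whose splitting field is unramified over $\G$ and whose cross-ratios nowhere reduce to $0$, $1$ or $\infty$.
\end{itemize}
Then there are an integer $m$ and an object $S_0$ over $k$ with an action of $\G[m]$, such that $S$ is the generic fibre of $(S_0\times\G)/\G[m]\to\G/\G[m]=\G$.
\end{lem}

\begin{proof}
After pulling back by a suitable multiplication $[m]$, the splitting field becomes $k'(\G)$, with $k'/k$ finite Galois. The cross-ratios are then morphisms $\G_{k'}\to\P^1\setminus\{0,1,\infty\}$, so they are constant.

They determine the split object. This is clear for a marked conic. A split del Pezzo surface is the blowup of points $p_1,\dots,p_r\in\P^2$. Put the first four in standard position. Then $p_j$ is determined by the cross-ratios of the projections from $p_1$ and from $p_2$.

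So over $k'(\G)$ the object is constant. Its automorphism scheme is finite, so the descent datum for $\Gal(k'/k)\times\G[m]$ is constant too.
\end{proof}

\section{Del Pezzo pencils}
\label{pencils}

We use the following facts on geometrically rational surfaces over a field of characteristic zero \cite{Is}. Here $n=8-K^2$ denotes the number of degenerate geometric fibres of a relatively minimal conic bundle.
\begin{itemize}
\item[(S1)] A surface with $K^2\ge5$ and a rational point is rational.
\item[(S2)] A conic bundle with $n=5$ is the blowup of a quartic del Pezzo surface of Picard rank one.
\item[(S3)] If $n=4$ or $n\ge6$, then every birational map to a Mori fibre surface is a composition of fibrewise transformations and of switches between the two conic bundles on a del Pezzo surface of degree $8-n$. In particular $n$ is preserved. For $n=6,7$ the two bundles are exchanged by the Geiser or Bertini involution.
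\end{itemize}

A {\sl conic structure} on $V$ is a rational map $V\dashrightarrow T$ whose generic fibre is birational to a conic, up to birational modification of $T$. We write $\beta$ for the Brauer class of this conic. On any normal model of $T$, we write $\Delta$ for the ramification divisor of $\beta$.

In the rest of this section $\dim V=3$. Thus $K$ is the function field of a complex curve, and rationally connected varieties over finite extensions of $K$ have rational points \cite{GHS}.

A {\sl del Pezzo pencil} is a rational map $f:V\dashrightarrow\P^1$, up to automorphisms of $\P^1$, whose generic fibre $S$ is birational to a smooth projective geometrically rational surface with $K^2\ge1$. We also write $f$ for the class of a fibre. Suppose that $f$ factors through a conic structure. Then (S3) gives $\Delta\cdot f\le7$, that is,
\begin{equation}
\label{neg}
-2\le(K_T+\qD)\cdot f<0,
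\end{equation}
on any smooth model of $T$ on which $f$ is a morphism.

A {\sl Mori model} of $f$ is either a del Pezzo surface of Picard rank one birational to $S$, or a conic structure through which $f$ factors. We define the {\sl regular} closed points $x\in\P^1_K$ of a Mori model as follows. In the first case, the surface should extend to a smooth projective scheme over the local ring $\mathcal O_x$. In the second case, the generic fibre of $T\dashrightarrow\P^1$ should extend to a smooth conic over $\mathcal O_x$ on which $\Delta$ is \'etale over $\mathcal O_x$.

In both cases, at a regular point $S$ has a birational model that is smooth and projective over $\mathcal O_x$. In the second case one takes the conic bundle of a maximal order \cite{AM}. We call $f$ {\sl $d$-small} if it has a Mori model with at most $d$ irregular geometric points.

\begin{lem}
\label{small}
There is an absolute constant $d$ with the following properties.
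\begin{enumerate}
\item Two distinct del Pezzo pencils that factor through one conic structure are both $d$-small.
\item Let $W\to T$ be a Mori fibre space birational to $V$, with $\dim T\ge1$. Suppose that $W$ is a birational contraction of a terminal weak Fano threefold of Picard rank two. Then every del Pezzo pencil that factors through $T$ is $d$-small. If $\dim T=2$, then $K_T+\qD$ is not pseudoeffective.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f$ be a del Pezzo pencil that factors through a conic structure. Choose $T$ smooth, with $\Delta$ a simple normal crossing divisor and $f$ a morphism. Let $N$ be a semiample divisor on $T$ with $N\cdot f>0$. By \eqref{neg} there is $s>0$ such that
$$D=K_T+\qD+sN$$
satisfies $D\cdot f=0$. We claim that {\sl if $D$ is not pseudoeffective, then $f$ is $d$-small for an absolute $d$}.

Represent $sN$ by a general divisor with small coefficients, and run the $D$-minimal model program over $\P^1$. On the resulting surface $T'$, Zariski's lemma gives $D\equiv-\delta f$. We have $\delta>0$, since $D$ is not pseudoeffective. So $\qD+sN+\delta f$ is a big boundary equivalent to $-K_{T'}$, and its log discrepancies are at least $3/4$. By (B1) the surface $T'$ is bounded, and then so is the pair $(T',\Delta)$. On a bounded log resolution, $f$ is a morphism. The number of its singular fibres is bounded by the Picard number. The number of fibres not transversal to $\Delta$ is bounded by the Hurwitz formula, since $\Delta\cdot f\le7$. All other points are regular. This proves the claim.

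For (1), let $N$ be the fibre of the second pencil. Then $D\cdot N<0$ by \eqref{neg}, and the claim applies.

For (2), note that $-K_W$ is big and movable. Suppose first that $\dim T=1$. A general anticanonical $\Q$-divisor on the weak Fano threefold gives a canonical log Calabi--Yau pair on it and on $W$. By (B1) both varieties are bounded, and $\vol(-K_W)\ge\epsilon$ for an absolute $\epsilon>0$. Restriction to a general fibre gives
$$\vol(-K_W-cf)\ge\epsilon-27c\qquad(c>0).$$
So $-K_W-(\epsilon/28)f$ is big, and $f$ has bounded degree. Hence the morphism $W\to T$ lies in a bounded family, and it has boundedly many singular fibres.

Suppose now that $\dim T=2$. Then $T$ has Picard rank one over $K$ and has Du Val singularities \cite{MP}. So it is a Du Val del Pezzo surface. The divisor $-(4K_T+\Delta)$ is the pushforward of the cycle $K_W^2$. It is effective and nonzero, as $-K_W$ is big and movable. This gives the last assertion, and shows that $(T,\Delta)$ is bounded.

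Let $N$ be the pullback of $-K_T$ to a model as above. Then $N^2\le9$ and $(K_T+\qD)\cdot N\le-\frac14$. By the claim we may assume that $D$ is pseudoeffective. Then $D\cdot N\ge0$ gives $s\ge1/36$, and \eqref{neg} gives $N\cdot f\le72$. Thus the triple $(T,\Delta,f)$ is bounded, and so is its number of irregular points.
\end{proof}

We now apply the Sarkisov program over $K$ \cite{Co,HM,Pr}, in the way it is combined with boundedness in \cite{BLZ}. A birational map between Mori fibre spaces is a composition of links. In a link from $W\to T$ to $W'\to T'$, both $T$ and $T'$ map with connected fibres onto a common base $R$. Moreover, the generic fibre of $W\to R$ is a birational contraction of a terminal weak Fano variety, whose Picard rank is two if $R$ is a point \cite[Sect.~3]{BLZ}.

\begin{prop}
\label{sark}
\begin{enumerate}
\item There is a constant $d(V)$ such that all del Pezzo pencils on $V$ are $d(V)$-small.
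\item If $K_T+\qD$ is pseudoeffective on a normal crossing model of a conic structure, then $V$ has no other conic structure.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $d$ be as in Lemma \ref{small}. It suffices to show that at most one del Pezzo pencil is not $d$-small. Let $f$ be such a pencil. The relative minimal model program gives a Mori fibre space $W\to T$ such that $f$ factors through $T$.

Consider a link starting from $W\to T$. By Lemma \ref{small}(2), $R$ is not a point. If $\dim R=\dim T$, then $f$ factors through $R$. If $\dim R=1$ and $\dim T=2$, then $W\to R$ is a del Pezzo pencil, and it equals $f$ by Lemma \ref{small}(1). In both cases $f$ factors through $T'$. So $f$ factors through the base of every Mori fibre space birational to $V$. By Lemma \ref{small}(1) again, two such pencils coincide.

(2) Blowing up a point of a normal crossing model adds a positive multiple of the exceptional curve to the pullback of $K_T+\qD$. Hence this divisor is pseudoeffective on all models. Realize the conic structure by a Mori fibre space, and consider a link starting from it. By Lemma \ref{small}(2), $R$ is not a point. By \eqref{neg} it is not a curve. So $R$ is a surface, and the link preserves the conic structure.
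\end{proof}

\begin{lem}
\label{switch}
Suppose that the generic fibre of a del Pezzo pencil is birational to a relatively minimal conic bundle with $n=4$, $6$ or $7$. Then all Mori models of the pencil have the same regular points.
\end{lem}

\begin{proof}
By (S3) it suffices to compare the two conic bundles $S\to C_1$ and $S\to C_2$ on a minimal quartic del Pezzo surface. They make $S$ a double cover of $C_1\times C_2$. Over a field that splits both conics, this cover is $w^2=q(y_1,y_2)$, with $q$ of bidegree $(2,2)$. Let $d_1(y_1)$ and $d_2(y_2)$ be the discriminants of $q$ with respect to the other variable. These binary quartics have the same invariants \cite[Sect.~6.1]{BH}. In particular they have the same cross-ratios and the same discriminant.

Let $x$ be regular for the first bundle. Work over the completion at $x$, with uniformizer $\pi$. The Galois action on $\Pic(\bar S)$ is unramified. So the four degenerate points on $C_2$ are defined over an unramified extension, and their cross-ratio does not degenerate. Hence $C_2$, like $C_1$, has a smooth model on which these points form an \'etale divisor. Both models are projective lines, because conics over the residue field have points.

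In the corresponding coordinates, $d_i=\pi^{k_i}g_i$, where the reduction $\bar g_i$ has four distinct roots. Equality of the discriminants gives $k_1=k_2$. Over the function field of $C_1\times C_2$, the Brauer classes of the two bundles are $\beta_i=(d_i,q)$. Thus
$$\beta_1+\beta_2=(g_1g_2,q).$$
The class $\beta_1$ has no residue along the special fibre. So the residue of $\beta_2$ is $1$ or $\bar g_1(y_1)\bar g_2(y_2)$ modulo squares. It is represented by a function of $y_2$ alone, so it is $1$. Hence $x$ is regular for the second bundle.
\end{proof}

\section{Large cyclic groups}
\label{cyclic}

\begin{rem}
\label{torus}
Let $(W,\Delta)$ be a projective pair over a field $F\supset\C$. Suppose that geometrically it lies in a bounded family, with an invariant polarization. If it has an automorphism of sufficiently large finite order, then $\G_m$ acts on it nontrivially over $F$ (cf.\ \cite{BZ,SV}).

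Indeed, the group of polarized automorphisms is linear, with bounded dimension and a bounded number of components. So a bounded power of the automorphism lies in an $F$-torus. Since $F$ contains all roots of unity, the torsion of an anisotropic $F$-torus is killed by the order of its splitting group. That order is bounded by Minkowski's theorem. So our torus is isotropic.
\end{rem}

\begin{rem}
\label{conic}
A variety with a nontrivial action of $\G_m$ is ruled, by Rosenlicht's theorem. The same is true of $V$ if it has a conic structure such that $\G_m$ acts nontrivially on a smooth open model of $T$ on which $\beta$ is unramified.

Indeed, write $K(T)=F(t)$, where $F$ is the field of invariants. Over $F$ we get a relatively minimal conic bundle over $\P^1$ that degenerates at most at $0$ and $\infty$. If it has a degenerate fibre, then the node of that fibre is a rational point, and the surface is rational by (S1). Otherwise $\beta$ comes from $\Br(F)$, and the surface is birational to the product of a conic with $\P^1$.
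\end{rem}

\begin{proof}[Proof of Theorem \ref{ruled}]
Suppose that $V$ is not ruled and that $\Bir(V)$ has unbounded finite subgroups. By (B2) it has cyclic subgroups $G$ of arbitrarily large order. Below, ``large'' means larger than a suitable constant depending only on $V$.

{\sl Step 1: the equivariant minimal model program.} Regularize $G$ and pass to a $G$-Mori fibre space $W\to T$ \cite{Pr}. Its generic fibre is a terminal Fano variety, so it is bounded. By Remarks \ref{torus} and \ref{conic}, the kernel of the action of $G$ on $T$ is bounded. So $G$ has large image in $\Aut(T)$, and $\dim T\ge1$. This settles the case $\dim V=1$.

If $\dim V=2$, then $T=\P^1$ and $G$ acts through a large group $\mu_N\subset\G_m$. By Remark \ref{conic}, the invariant divisor $\Delta$ is not contained in $\{0,\infty\}$. So $n\ge N$. This is impossible for large $N$, since by (S3) a value $n\ge8$ is determined by $V$. From now on $\dim V=3$.

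{\sl Step 2: there is a $G$-invariant del Pezzo pencil on whose base $G$ has large image.} This is clear if $\dim T=1$. Let $\dim T=2$, and pass to a $G$-equivariant normal crossing model of $(T,\Delta)$.

Suppose that $K_T+\qD$ is pseudoeffective. By Proposition \ref{sark}(2), the conic structure does not depend on $G$. The observation on blowups in the proof of that proposition shows that all its normal crossing models $(T,\qD)$ have the same minimal model. So $\Bir(V)$ acts biregularly on this fixed pair. The automorphisms of the pair that act trivially on the geometric N\'eron--Severi lattice form a linear algebraic group. This group is finite. Otherwise, on an equivariant resolution, a general orbit closure $\ell$ of a one-parameter subgroup would satisfy $K\cdot\ell\le-2$ and $\Delta\cdot\ell\le2$, contradicting pseudoeffectivity. By Minkowski's theorem the image of $G$ is bounded, which is a contradiction.

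So $K_T+\qD$ is not pseudoeffective. The $G$-minimal model program for $(T,\qD)$ ends with a log Fano fibration $T'\to R$, whose log discrepancies are at least $3/4$. If $R$ is a point, then $(T',\Delta)$ is bounded by (B1). If $R$ is a curve, then the generic fibre is a conic with at most $7$ marked points. In both cases, Remarks \ref{torus} and \ref{conic} show that $G$ acts on $R$ with bounded kernel. So $R$ is a curve, and $V\dashrightarrow R$ is the required pencil.

{\sl Step 3: the generic fibre.} Choose a coordinate $t$ on the base of the pencil in which $G$ acts through $\mu_N$, where $N>d(V)$. Let $S$ be a minimal model of the generic fibre over $F=K(t)$. Its birational type is invariant under $t\mapsto\zeta t$ for $\zeta\in\mu_N$. Fix a Mori model with at most $d(V)$ irregular geometric points. Every $\mu_N$-orbit in $\G_m$ contains a regular point. Therefore
\begin{equation}
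\label{every}
\text{$S$ has a smooth projective birational model at every closed point of $\G_m$.}
\end{equation}
By (S2) and (S3) there are three cases.

Suppose that $S$ is a del Pezzo surface of Picard rank one with $K_S^2\le4$. Apply Theorem \ref{good} with $\BB=Z\times\P^1$. It shows that $S$ is good at every closed point of $\G_m$. By Lemma \ref{homog}, the group $\G_m$ acts nontrivially on a model of $V$. So $V$ is ruled.

Suppose that $S$ is a conic bundle with $n=4$, $6$ or $7$. By Lemma \ref{switch} the set of regular points is $\mu_N$-invariant, so it contains $\G_m$. Apply Lemma \ref{homog} to the base conic with its divisor $\Delta$. The resulting smooth model over $\G_m$ is the one in the definition of a regular point, because such a model is unique. So $\Delta$ has no vertical components on it. By Remark \ref{conic}, $V$ is ruled.

Suppose finally that $K_S^2\ge5$. Elagin, Schneider and Shinder \cite{ESS} attach to such a surface a finite collection of pairs $(L,\alpha)$, its nontrivial atoms. Here $L/F$ is the field of definition of the isomorphism class of an exceptional bundle on $\bar S$, and $0\ne\alpha\in\Br(L)$ is the obstruction to descending that bundle. The collection is a birational invariant and is compatible with field extensions. It is empty exactly when the surface is rational. Two such surfaces with the same collection are birational.

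On any model, the fields $L$ lie in the splitting field of the Picard group. By \eqref{every} they are unramified over $\G_m$. By \eqref{every}, Hensel's lemma and (S1), the surface $S$ becomes rational over the henselization at each closed point of $\G_m$. So the classes $\alpha$ are unramified as well. Hence each pair has the form
$$L=K'(s),\quad s^m=bt,\quad \alpha=\chi\cup(s),$$
with $K'/K$ finite, $b\in K'^*$ and $\chi\in H^1(K',\Q/\Z)$.

Let $u$ be an indeterminate and let $r>0$ be sufficiently divisible. Over $K(u)$, the substitution $t\mapsto u^rt$ preserves all these pairs. It therefore lifts to an automorphism $\varphi$ of the field $K(V)(u)$ over $K(u)$. Let $\nu$ be the $u$-adic valuation. Then $\nu\circ\varphi$ is a divisorial valuation with residue field isomorphic to $K(V)$. It is positive on both $u$ and $t$. So its centre on the smooth variety $V\times\mathbb A^1$ is a proper subvariety of $V\times\{0\}$. By Abhyankar's theorem its residue field is ruled. Thus $V$ is ruled in this case too.
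\end{proof}

\section{Fourfolds}
\label{end}

\begin{proof}[End of the proof of Theorem \ref{main}]
Assume (1) or (2). By Corollary \ref{star}, $V$ is birational to $S\times\P^1$ for some $S$ over $K$, and $\Gamma$ is infinite. Let $B\ne0$ be the identity component of the Zariski closure of $\Gamma$ in $A$. It acts faithfully on $Z$.

If $\dim Z=3$, then $X$ is birational to $Z\times\P^1$. This is type (a).

If $\dim Z=2$, then $S$ is a conic. Its class $\beta$ generates the kernel of $\Br(K)\to\Br(K(V))$, so $\beta$ is $\Gamma$-invariant. Its ramification divisor is then invariant under $\Gamma$, hence under $B$. This is type (b).

Let $\dim Z=1$, so that $Z=B$ is an elliptic curve. We may take $S$ to be a minimal geometrically rational surface. It has a $K$-point. If $K_S^2\ge5$, then $S$ is rational by (S1), and $Y=Z\times\P^2$ is of type (a).

Let $K_S^2\le4$. The threefold $V$ has smooth projective reduction outside a finite subset of $Z$. Its birational type is invariant under the infinite group $\Gamma$ of translations. So at every point of $Z$ some birational model of $V$ has smooth projective reduction. By Theorem \ref{good}, the surface $S$ is good at every point of $Z$.

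If $S$ has Picard rank one, then Lemma \ref{homog} gives $Y=(S_0\times B)/B[m]$. This is type (a).

If $S$ is a conic bundle, apply Lemma \ref{homog} to its base, marked by the degenerate fibres. We find that $Y$ is a conic bundle over $T=(\P^1\times B)/B[m]$. The horizontal part of $\Delta$ is $B$-invariant and \'etale over $Z$. The residues of $\beta$ along this part are unramified, because $\Pic(\bar S)$ is. By the reciprocity law \cite{AM}, the residue of $\beta$ along a fibre of $T\to Z$ is then an unramified double cover of $\P^1$, so it is trivial. Hence $\Delta$ has no vertical components and is $B$-invariant. This is type (b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKMW} D. Abramovich, K. Karu, K. Matsuki, J. W\l odarczyk, {\em Torification and factorization of birational maps}. J. Amer. Math. Soc. {\bf 15} (2002), 531--572.

\bibitem{AM} M. Artin, D. Mumford, {\em Some elementary examples of unirational varieties which are not rational}. Proc. London Math. Soc. {\bf 25} (1972), 75--95.

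\bibitem{BZ} T. Bandman, Yu. G. Zarhin, {\em Jordan groups, conic bundles and abelian varieties}. Algebraic Geometry {\bf 4} (2017), 229--246.

\bibitem{BFGMP} V. Benedetti, A. Fay, J. Gu\'er\'e, L. Manivel, N. Perrin, {\em An atomic criterion for irrationality without quantum computations}. arXiv:2607.26718.

\bibitem{BH} M. Bhargava, W. Ho, {\em Coregular spaces and genus one curves}. Camb. J. Math. {\bf 4} (2016), 1--119.

\bibitem{Bi} C. Birkar, {\em Singularities of linear systems and boundedness of Fano varieties}. Ann. of Math. {\bf 193} (2021), 347--405.

\bibitem{BLZ} J. Blanc, S. Lamy, S. Zimmermann, {\em Quotients of higher-dimensional Cremona groups}. Acta Math. {\bf 226} (2021), 211--318.

\bibitem{CKK} L. F. Cavenaghi, L. Katzarkov, M. Kontsevich, {\em Atoms meet symbols}. Preprint, 2025.

\bibitem{CKPZ} L. F. Cavenaghi, L. Katzarkov, D. Pomerleano, Z. Zhang, {\em An atomic approach to Shokurov's conic-bundle conjecture}. arXiv:2610.41174.

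\bibitem{Co} A. Corti, {\em Factoring birational maps of threefolds after Sarkisov}. J. Algebraic Geom. {\bf 4} (1995), 223--254.

\bibitem{ESS} A. Elagin, J. Schneider, E. Shinder, {\em Atomic decompositions for derived categories of $G$-surfaces}. arXiv:2512.05064.

\bibitem{GHS} T. Graber, J. Harris, J. Starr, {\em Families of rationally connected varieties}. J. Amer. Math. Soc. {\bf 16} (2003), 57--67.

\bibitem{Gu} A. Guld, {\em Finite subgroups of the birational automorphism group are `almost' nilpotent of class at most two}. Preprint, 2020.

\bibitem{HM} C. Hacon, J. McKernan, {\em The Sarkisov program}. J. Algebraic Geom. {\bf 22} (2013), 389--405.

\bibitem{I1} H. Iritani, {\em Quantum cohomology of blowups}. arXiv:2307.13555.

\bibitem{I2} H. Iritani, {\em Notes on the decomposition theorem for blowups}. arXiv:2604.10028.

\bibitem{Is} V. A. Iskovskikh, {\em Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}. Russian Math. Surveys {\bf 51} (1996), 585--652.

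\bibitem{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, {\em Birational invariants from Hodge structures and quantum multiplication}. arXiv:2508.05105.

\bibitem{MP} S. Mori, Yu. Prokhorov, {\em On $\Q$-conic bundles}. Publ. Res. Inst. Math. Sci. {\bf 44} (2008), 315--369.

\bibitem{Mu} D. Mumford, {\em On the equations defining abelian varieties. I}. Invent. Math. {\bf 1} (1966), 287--354.

\bibitem{Po11} V. L. Popov, {\em On the Makar-Limanov, Derksen invariants, and finite automorphism groups of algebraic varieties}. CRM Proc. Lecture Notes {\bf 54} (2011), 289--311.

\bibitem{Po14} V. L. Popov, {\em Jordan groups and automorphism groups of algebraic varieties}. Springer Proc. Math. Stat. {\bf 79} (2014), 185--213.

\bibitem{Pr} Yu. Prokhorov, {\em Equivariant minimal model program}. Russian Math. Surveys {\bf 76} (2021), 461--542.

\bibitem{PS14} Yu. Prokhorov, C. Shramov, {\em Jordan property for groups of birational selfmaps}. Compos. Math. {\bf 150} (2014), 2054--2072.

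\bibitem{PS16} Yu. Prokhorov, C. Shramov, {\em Jordan property for Cremona groups}. Amer. J. Math. {\bf 138} (2016), 403--418.

\bibitem{PS18} Yu. Prokhorov, C. Shramov, {\em Finite groups of birational selfmaps of threefolds}. Math. Res. Lett. {\bf 25} (2018), 957--972.

\bibitem{Se} P. Seidel, {\em Lectures on four-dimensional Dehn twists}. Lecture Notes in Math. {\bf 1938} (2008), 231--267.

\bibitem{SV} C. Shramov, V. Vologodsky, {\em Automorphisms of pointless surfaces}. arXiv:1807.06477.

\bibitem{Za} Yu. G. Zarhin, {\em Theta groups and products of abelian and rational varieties}. arXiv:1006.1112.

\end{thebibliography}

\end{document}
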